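\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\numberwithin{equation}{section}

\title{Stability and selection of the critical front in the extended Fisher-KPP equation over the whole parameter range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Avery and Gar\'enaux proved that the critical front of $u_t=-\delta^2u_{xxxx}+u_{xx}+f(u)$ is spectrally stable when $\delta$ is small. We treat every $\delta>0$, for a class of reaction terms with $f'\le f'(0)$ that contains $u-u^3$. The critical front exists, is unique, and has no unstable point spectrum and no resonance. It is a traveling wave if $12\delta^2f'(0)\le1$ and a time-periodic front otherwise. We then prove that an open and dense set of steep initial data, of arbitrary size and sign, converges to a critical front. The delay is $\frac{3}{2\eta_*}\log t$, where $\eta_*$ is the decay rate of the front, except at the threshold $12\delta^2f'(0)=1$, where it is $\frac{4}{3\eta_*}\log t$. The same proof gives selection of the pulled pattern-forming front in the Swift-Hohenberg equation.
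\end{abstract}

\section{Introduction}

\subsection{Background and main results}

We study invasion of the unstable state $u\equiv0$ in the extended Fisher-KPP equation
\begin{equation}\label{e:efk}
u_t=-\delta^2u_{xxxx}+u_{xx}+f(u),\qquad \delta>0,
\end{equation}
scaled so that $f'(0)=1$. For $f(u)=u-u^3$, Dee and van Saarloos \cite{DvS} predicted that steep initial data spread at the linear spreading speed, and that the front changes character at $\bar\delta=1/\sqrt{12}$: below this value it is a traveling wave, and above it the front oscillates and deposits a periodic pattern. This is an instance of the marginal stability conjecture \cite{DL}. Since \eqref{e:efk} has no comparison principle, the classical arguments for $\delta=0$ do not apply.

Traveling waves were constructed for all speeds in \cite{BHV}, without the tail asymptotics needed for stability. For small $\delta$, Rottsch\"afer and Wayne \cite{RW} proved existence and stability of monotone fronts. Avery and Gar\'enaux \cite{AG} showed, again for small $\delta$, that the critical front has neither unstable eigenvalues nor a resonance, and they expected the same for larger $\delta$. By the work of Avery and Scheel \cite{AS1,AS2} (see also \cite{Av}), these spectral properties imply sharp decay of small perturbations and selection of the front by some open set of steep data. For pulled pattern-forming fronts in \eqref{e:efk} and in the Swift-Hohenberg equation, there are upper bounds on the speed \cite{CE,ESS} and formal expansions of the position and phase \cite{ESS}. The review \cite{AHS} lists stability and selection of the critical Swift-Hohenberg front as unknown. Selection of a \emph{pushed} pattern-forming front was recently proved for the FitzHugh-Nagumo system \cite{ACR}.

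Except in Corollary \ref{c:kpp}, we assume that $f\in C^{1,1}_{\rm loc}(\R)$ has exactly three zeros $u_-<0<1$, and that
\begin{equation}\label{e:F}\tag{F}
f'(u)\le f'(0)=1\ \text{ for all }u,\qquad f'(1)<0,\qquad \limsup_{|u|\to\infty}f(u)/u<0 .
\end{equation}
The linearization at $0$ singles out a decay rate $\eta_*>0$ and a wavenumber $k_*\ge0$ \cite{DvS}, given by
\[
\eta_*^2=\frac{1-\sqrt{1-12\delta^2}}{6\delta^2},\ \ k_*=0\quad(\delta\le\bar\delta),\qquad
\eta_*^2=\frac{1+\sqrt{7+24\delta^2}}{24\delta^2},\ \ k_*^2=3\eta_*^2-\frac1{2\delta^2}\quad(\delta>\bar\delta).
\]
The linear spreading speed and frequency are
\[
c_*=2\eta_*-4\delta^2\eta_*^3+12\delta^2\eta_*k_*^2,\qquad \Omega_*=8\delta^2\eta_*k_*^3 .
\]
The corresponding root of the dispersion relation has multiplicity $n=2$ if $\delta\ne\bar\delta$ and $n=3$ if $\delta=\bar\delta$. We set $\theta=1/n$. In the frame moving with speed $c_*$, equation \eqref{e:efk} reads
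\begin{equation}\label{e:mov}
u_t=-\delta^2u_{xxxx}+u_{xx}+c_*u_x+f(u).
\end{equation}
We call a function of $(t,x)$ \emph{coherent} if it is independent of $t$ in the case $\delta\le\bar\delta$, and periodic in $t$ with period $T_*=2\pi/\Omega_*$ in the case $\delta>\bar\delta$. In the first case we set $\K=\R$ and $T_*=1$, and in the second $\K=\C$.

\begin{thm}[Existence and uniqueness of the critical front]\label{t:ex}
Let $\delta>0$. For each $a\in\K$, equation \eqref{e:mov} has exactly one bounded coherent solution $q_a$ such that
\begin{equation}\label{e:tail}
e^{\eta_*x}q_a(t,x)=\real\big[P(x)e^{i(k_*x+\Omega_*t)}\big]+\rO(e^{-\mu x}),\qquad x\to\infty,
\end{equation}
for some $\mu>0$ and some polynomial $P(x)=ax^{n-1}+\rO(x^{n-2})$. The critical front $q_*:=q_1$ has the following properties.
\begin{enumerate}
\item[(i)] If $\delta\le\bar\delta$, then $q_*>0$ and $q_*(-\infty)=1$. Up to translation, $q_*$ is the only traveling wave from $1$ to $0$ with speed $c_*$. Likewise $q_{-1}<0$ and $q_{-1}(-\infty)=u_-$.
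\item[(ii)] If $\delta>\bar\delta$, every sequence $t_j\to\infty$ has a subsequence along which $q_*(t_j,\cdot-c_*t_j)$ converges locally uniformly to a nonzero, $c_*T_*$-periodic stationary solution $u_\infty$ of \eqref{e:efk}. If $f$ is odd, then $u_\infty(\cdot+c_*T_*/2)=-u_\infty$, so that $u_\infty$ is not constant.
\end{enumerate}
\end{thm}

By uniqueness, $q_0=0$ and
\begin{equation}\label{e:sym}
q_a(t+t_0,x-x_0)=q_{a'}(t,x),\qquad a'=a\,e^{(\eta_*-ik_*)x_0+i\Omega_*t_0}.
\end{equation}
Hence each $q_a$ with $a\neq0$ is a translate of $q_*$, or of $q_{-1}$ when $\delta\le\bar\delta$ and $a<0$.

As in \cite{AG}, let $\omega_*$ and $\rho_r$ be smooth positive weights which equal $1$ for $x\le-1$, and equal $e^{\eta_*x}$ and $\jb{x}^r=(1+x^2)^{r/2}$, respectively, for $x\ge1$. Let $\mathcal A=-\delta^2\partial_x^4+\partial_x^2+c_*\partial_x+f'(q_*)$ and $\mathcal L=\omega_*\mathcal A\omega_*^{-1}$.

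\begin{thm}[Spectral stability]\label{t:spec}
Let $\delta>0$ and $\real\lambda\ge0$. If $v$ is a coherent solution of $v_t+\lambda v=\mathcal Av$ and $\omega_*v$ is bounded, then $v=0$. In particular, for every $\delta\le\bar\delta$ the operator $\mathcal L$ has no eigenvalue in $\{\real\lambda\ge0\}$, and $\mathcal Lu=0$ has no nonzero bounded solution.
\end{thm}

For traveling waves only the values of $f$ on the range of $q_*$ matter, so we can also treat the concave reaction terms of \cite{AG}. Set $m_*=\max_{\nu>0}(-\delta^2\nu^4+\nu^2+c_*\nu)$.

\begin{corollary}[Concave reaction terms]\label{c:kpp}
Let $0<\delta\le\bar\delta$. Then $m_*\ge\max\{8,1/(4\delta^2)\}$. Let $f$ be smooth, with $f(0)=f(1)=0$ and $f'(0)=1$, and suppose that either
\begin{enumerate}
\item[(a)] $f$ is concave on $[0,\infty)$, or
\item[(b)] $f$ is concave on $[0,1]$ and $f'(1)>-m_*$.
\end{enumerate}
Then \eqref{e:efk} has a positive traveling wave $q_*$ from $1$ to $0$ with speed $c_*$, which satisfies \eqref{e:tail} with $a=1$ and the conclusion of Theorem \ref{t:spec}. In case (b) it is monotone.
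\end{corollary}

Case (b) applies to every $f$ that is concave on $[0,1]$ once $\delta$ is small, so it contains the spectral stability theorem of \cite{AG}. For $u-u^2$ both cases apply up to and including $\bar\delta$. For $\delta<\bar\delta$, the corollary and Lemma \ref{l:symbol} give the hypotheses of \cite{AS1,AS2}. The local nonlinear results deduced from them in \cite{AG} therefore hold in this whole range.

Our last theorem is global, and it does not use \cite{AS1,AS2}. Fix $r>2$ and let $X$ be the space of real functions with $\|u_0\|_X=\|\rho_r\omega_*u_0\|_{L^\infty}<\infty$. It contains all bounded functions that vanish on a right half-line.

\begin{thm}[Front selection]\label{t:sel}
Let $\delta>0$. There are $\kappa>0$ and a continuous map $A:X\to\K$ such that for every $u_0\in X$ the solution of \eqref{e:efk} satisfies, as $t\to\infty$,
\begin{equation}\label{e:sel}
\sup_{\eta_*x\,\ge\,-(1+\theta+\kappa)\log t}\big|u(t,c_*t+x)-q_{a(t)}(t,x)\big|=\rO(t^{-\kappa}),\qquad a(t)=A(u_0)\,t^{-1-\theta}.
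\end{equation}
The set $\mathcal U=\{u_0\in X:A(u_0)\ne0\}$ is open and dense in $X$. If $v$ is bounded and compactly supported and $\int e^{(\eta_*-ik_*)x}v\,dx\ne0$, then $\eps v\in\mathcal U$ for all small $\eps>0$; for $\delta\le\bar\delta$, $A(\eps v)$ has the sign of this integral.
\end{thm}

In view of \eqref{e:sym}, for $u_0\in\mathcal U$ the front is located at
\[
\sigma(t)=c_*t-\frac{1+\theta}{\eta_*}\log t+\frac{\log|A(u_0)|}{\eta_*},\qquad
1+\theta=\begin{cases}3/2,&\delta\ne\bar\delta,\\ 4/3,&\delta=\bar\delta.\end{cases}
\]
If $\delta\le\bar\delta$, then $u(t,\sigma(t)+\cdot)\to q_{\pm1}$ according to the sign of $A(u_0)$. If $\delta>\bar\delta$, then
\[
u(t,\sigma(t)+\cdot)-q_*(t+\varphi(t),\cdot)\to0,\qquad \Omega_*\varphi(t)=\arg A(u_0)+k_*(\sigma(t)-c_*t).
\]
Both limits are uniform on right half-lines. For $\delta\neq\bar\delta$, these logarithmic shifts are the ones predicted in \cite{EvS,ESS}.

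\begin{corollary}[Swift-Hohenberg equation]\label{c:sh}
For every $\gamma>0$, the statements of Theorems \ref{t:ex}--\ref{t:sel} for the case $\delta>\bar\delta$ hold for $u_t=-(1+\partial_x^2)^2u+\gamma u-u^3$ and its linearization, with $n=2$ and
\[
24\eta_*^4+4\eta_*^2=\gamma,\qquad k_*^2=1+3\eta_*^2,\qquad c_*=8\eta_*+32\eta_*^3,\qquad\Omega_*=8\eta_*k_*^3 .
\]
\end{corollary}

\subsection{Remarks}

\noindent\textbf{General approach -- absorption.} In the weight $e^{\eta_*x}$, the difference of two solutions solves a linear equation with a nonnegative potential, and its $L^2$ norm does not increase. Weighted estimates exploiting the sign of the nonlinearity were used in \cite{CE,ESS} to bound the speed, and weighted energies were used in \cite{RW} for local stability. Here they lead quickly to Theorems \ref{t:ex} and \ref{t:spec}. For Theorem \ref{t:sel} we follow the familiar picture in which the wake acts as an absorbing boundary for the leading edge \cite{EvS,HNRR}. We justify it by showing that the adjoint linear flow has a universal self-similar profile for \emph{every} absorbing potential. The potential enters only through a scalar factor, which we never need to compute. This is why no information on the wake is required.

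\medskip\noindent\textbf{Assumptions on $f$.} The inequality $f'\le f'(0)$ follows from concavity on $u\geq 0$. It is stronger than the condition $0<f(u)\le f'(0)u$ on $(0,1)$, under which the results of \cite{AG} also hold for small $\delta$. We do not treat that larger class. Theorem \ref{t:sel} uses \eqref{e:F} for both signs of $u$, so it covers $u-u^3$ and $u-u|u|$ but not $u-u^2$.

\medskip\noindent\textbf{What is not claimed.} The exponent $\kappa$ is not optimized. We do not prove that $u_\infty$ is unique or stable, or that $c_*T_*$ is its minimal period. For data with $A(u_0)=0$, estimate \eqref{e:sel} says only that the solution falls further behind. Such data cannot be avoided: for odd $f$ and $\delta\le\bar\delta$ the map $A$ is odd and real, so it vanishes on every path from $u_0$ to $-u_0$.

\medskip\noindent\textbf{Additional notation.} We write $\|\cdot\|$ for the norm of $L^2(\R)$, and $\hat z(k)=\int e^{-ikx}z\,dx$. We set $g(u)=u-f(u)$ and $F(u)=\int_0^uf$. Positive constants $c$ and $C$ may change from line to line.

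\medskip\noindent\textbf{Outline.} Section \ref{s:prelim} collects the energy estimates. Sections \ref{s:ex} and \ref{s:spec} prove Theorems \ref{t:ex} and \ref{t:spec}. Section \ref{s:adj} analyzes the adjoint flow, and Section \ref{s:sel} proves Theorem \ref{t:sel}.

\section{Preliminaries}\label{s:prelim}

\subsection{The weighted equation}

If $u_1,u_2$ are bounded solutions of \eqref{e:mov}, then $z=e^{\eta_*x}(u_1-u_2)$ solves
\begin{equation}\label{e:lin}
z_t=\cS z-Vz,
\end{equation}
where $V=\int_0^1g'(su_1+(1-s)u_2)\,ds$. By \eqref{e:F},
\begin{equation}\label{e:V}
0\le V\le C(|u_1|+|u_2|).
\end{equation}
Here $\cS=S(\partial_x)$, with $S(\nu)=-\delta^2(\nu-\eta_*)^4+(\nu-\eta_*)^2+c_*(\nu-\eta_*)+1$. Inserting the values of $\eta_*$ and $c_*$ gives
\begin{equation}\label{e:S}
S(\nu)=-\delta^2(\nu^2+k_*^2)^2+\alpha\nu^2+4\delta^2\eta_*(\nu^3+3k_*^2\nu),\qquad\alpha=\sqrt{\max\{1-12\delta^2,0\}} .
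\end{equation}
Note that $\alpha k_*=0$. For $\delta\le\bar\delta$ we have the factorization
\begin{equation}\label{e:fact}
S(\nu)=\delta^2\nu^2(\nu+\nu_-)(\nu_+-\nu),\qquad \nu_-\ge0,\quad\nu_+=\nu_-+4\eta_* .
\end{equation}

\begin{lemma}\label{l:symbol}
For $k\in\R$ we have $\real S(ik)=-\delta^2(k^2-k_*^2)^2-\alpha k^2$. Moreover,
\begin{align}
S(ik_*+\nu)&=i\Omega_*+D\nu^n+\rO(\nu^{n+1})\quad\text{with }\real D>0,\label{e:root}\\
\real S(\mu+ik)&\le-\tfrac12\delta^2(k^2-k_*^2)^2+C\mu^n\quad\text{for }0\le\mu\le\eta_*.\label{e:shift}
\end{align}
\end{lemma}

\begin{proof}
The first two claims are read off from \eqref{e:S}, with $D=\alpha+4\delta^2k_*^2+12i\delta^2\eta_*k_*$ if $n=2$ and $D=4\delta^2\eta_*$ if $n=3$. For $n=2$, \eqref{e:shift} follows from Young's inequality and
\[
\real S(\mu+ik)=\real S(ik)+12\delta^2\eta_*\mu(k_*^2-k^2)+\rO(\mu^2\jb{k}^2).
\]
For $n=3$ we have $\real S(\mu+ik)=-\delta^2k^4-6\delta^2\mu(2\eta_*-\mu)k^2+\delta^2\mu^3(4\eta_*-\mu)$.
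\end{proof}

The kernel of $e^{t\cS}$ decays faster than any exponential. Hence, for bounded $V$, equation \eqref{e:lin} is well posed in exponentially weighted $L^2$ and $L^\infty$ spaces, and the solutions in different spaces agree. If $V\ge0$, Lemma \ref{l:symbol} gives
\begin{gather}
\frac12\frac d{dt}\|z\|^2=-\cD(z)-\int Vz^2\,dx,\qquad\cD(z):=\delta^2\|z''+k_*^2z\|^2+\alpha\|z'\|^2,\label{e:energy}\\
\|e^{-\mu x}z(t)\|\le e^{C\mu^nt}\|e^{-\mu x}z(0)\|,\qquad0\le\mu\le\eta_*.\label{e:weighted}
\end{gather}
Both hold also for the adjoint $\cS^*=S(-\partial_x)$, with $e^{\mu x}$ in place of $e^{-\mu x}$. Finally, variation of constants for $\partial_x^2+k_*^2$ shows that
\begin{equation}\label{e:poinc}
|z(x)|+|z'(x)|\le C(1+x-x_0)^{3/2}\big(\cD(z)^{1/2}+\|z\|_{L^2(x_0-1,x_0)}\big),\qquad x\ge x_0 .
\end{equation}

\subsection{Uniform bounds}

\begin{lemma}\label{l:bound}
Let $\psi(t,x)$ be smooth and bounded with all derivatives, and let $0\le\eps\le1$. Add $-\eps(u-\psi)$ to the right side of \eqref{e:mov}. For $u(0)\in L^\infty$ the solution is global and bounded. For $t\ge1$, the functions $u_t$, $u_{xt}$ and $\partial_x^ju$, $j\le5$, are bounded and H\"older continuous. All bounds are uniform in $\eps$ and for $u(0)$ in bounded sets.
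\end{lemma}

\begin{proof}
By local existence and smoothing we may assume $u(0)\in W^{1,\infty}$. Let $\varrho=\operatorname{sech}(\mu(x-x_0))$ with $\mu$ small, so that $|\varrho'|,|\varrho''|\le\mu\varrho$. Integration by parts gives
\begin{equation}\label{e:ul}
\int\varrho\,v\,(-\delta^2v''''+v''+c_*v')\le-\frac12\int\varrho\,v'^2+C\mu\int\varrho\,v^2 .
\end{equation}
Apply this to $v=u$ and $v=u_x$, and use $uf(u)\le C-cu^2$ and $f'\le1$. The added term contributes at most a constant. Thus $Y=\int\varrho\,(u^2+\frac14u_x^2)$ satisfies $Y'\le C-cY$. Since $u(t,x_0)^2\le CY(t)$ and $x_0$ is arbitrary, $u$ is bounded. The rest is parabolic regularity.
\end{proof}

\subsection{Two rigidity lemmas}

\begin{lemma}\label{l:liouville}
Let $V\ge0$ be bounded and $\real\lambda\ge0$. If $\phi$ is a complex-valued coherent solution of $\phi_t+\lambda\phi=\cS\phi-V\phi$ with $|\phi|\le C\min\{1,e^{\eta_*x}\}$, then $\phi=0$.
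\end{lemma}

\begin{proof}
For small $\mu>0$, the function $\phi_\mu=e^{-\mu x}\phi$ satisfies $\|\phi_\mu\|^2\le C/\mu$. It solves the same equation with $S(\partial_x+\mu)$ in place of $\cS$. Integrating its energy identity over a period and using \eqref{e:shift}, we find
\[
\int_0^{T_*}\|(\partial_x^2+k_*^2)\phi_\mu\|^2\,dt\le C\mu^n\int_0^{T_*}\|\phi_\mu\|^2\,dt\le C\mu .
\]
Letting $\mu\to0$ gives $\phi_{xx}+k_*^2\phi=0$. Since $\phi$ decays at $-\infty$, it vanishes.
\end{proof}

\begin{lemma}\label{l:flux}
Let $\delta\le\bar\delta$. Let $q\neq\tilde q$ be stationary solutions of \eqref{e:mov} on a common interval $(-\infty,x_1)$, $x_1\le\infty$, which are bounded near $-\infty$. Then $z=e^{\eta_*x}(q-\tilde q)$ satisfies $J>0$ and $J'\ge0$, where
\[
J=-\delta^2(zz'''-z'z'')+4\delta^2\eta_*\big(zz''-\tfrac12z'^2\big)+\alpha zz' .
\]
In particular $(q,q')\ne(\tilde q,\tilde q')$ at every point.
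\end{lemma}

\begin{proof}
By the equation and interpolation, the derivatives of $q$ and $\tilde q$ up to order three are bounded near $-\infty$, so $J(-\infty)=0$. From $\cS z=Vz$ we get $J'=\delta^2z''^2+\alpha z'^2+Vz^2$. If $J(x)=0$, then $z''=0$ on $(-\infty,x)$, and hence $z\equiv0$. Finally, $J$ vanishes wherever $z=z'=0$.
\end{proof}

\section{Existence of the critical front -- proof of Theorem \ref{t:ex}}\label{s:ex}

Fix $a\in\K$ and a smooth $\chi$ with $\chi=0$ for $x\le0$ and $\chi=1$ for $x\ge1$. Set
\[
\Psi=\chi(x)\real\big[ax^{n-1}e^{i(k_*x+\Omega_*t)}\big],\qquad\psi=e^{-\eta_*x}\Psi .
\]
By \eqref{e:root}, $\Psi_t=\cS\Psi$ for $x\ge1$. Since $g(\psi)=\rO(\psi^2)$, the residual $\mathcal R=\cS\Psi-\Psi_t-e^{\eta_*x}g(\psi)$ is $\rO(e^{-\eta_*x/2})$. It vanishes for $x\le0$.

\begin{lemma}\label{l:constr}
Equation \eqref{e:mov} has a bounded coherent solution $q$ with $\int_0^{T_*}\cD(e^{\eta_*x}q-\Psi)\,dt<\infty$.
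\end{lemma}

\begin{proof}
Let $u$ solve the damped equation of Lemma \ref{l:bound} with $\eps>0$ and $u(0)=\psi(0)$. Then $z=e^{\eta_*x}(u-\psi)$ solves
\[
z_t=\cS z-\eps z-Vz+\mathcal R,\qquad z(0)=0,
\]
with a bounded $V\ge0$, so $z(t)\in L^2$. The damped equation is invariant under $t\mapsto t+T_*$, and the weighted difference of two of its solutions solves \eqref{e:lin} with $V\ge\eps$. Therefore $\|z(t+T_*)-z(t)\|\le e^{-\eps t}\|z(T_*)\|$, and $z(\cdot+jT_*)$ converges as $j\to\infty$ to a periodic solution $z_\eps$. If $\delta\le\bar\delta$, the same estimate holds for every time shift, and $z_\eps$ is stationary.

The functions $u_\eps=\psi+e^{-\eta_*x}z_\eps$ inherit the uniform bounds of Lemma \ref{l:bound}. In particular $z_\eps$ is uniformly bounded for $-1\le x\le0$. The energy identity over one period and \eqref{e:poinc} give
\[
\int_0^{T_*}\cD(z_\eps)\,dt\le\int_0^{T_*}\!\!\int \mathcal R\,z_\eps\,dx\,dt\le C\int_0^{T_*}\big(1+\cD(z_\eps)^{1/2}\big)\,dt .
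\]
So the left side is bounded independently of $\eps$. Let $\eps\to0$ along a subsequence, using the Arzel\`a-Ascoli theorem and Fatou's lemma.
\end{proof}

\begin{lemma}\label{l:tail}
This solution satisfies \eqref{e:tail}, and no other bounded coherent solution does.
\end{lemma}

\begin{proof}
Let $w=e^{\eta_*x}q$. By \eqref{e:poinc}, $\|w(\cdot,x)\|_{L^2(0,T_*)}\le C\jb{x}^2$. Since $q_t$ is bounded,
\[
\sup_t|q(t,x)|\le C\|q(\cdot,x)\|_{L^2(0,T_*)}^{2/3}\le Ce^{-\eta_*x/2},\qquad x\ge0 .
\]
Hence $N=e^{\eta_*x}g(q)=\rO(|qw|)$ satisfies $e^{\mu|x|}N\in L^2((0,T_*)\times\R)$ for small $\mu>0$.

If $\delta\le\bar\delta$, then $\cS w=N$, and the only imaginary root of $S$ is $0$, with multiplicity $n$. Variation of constants gives $w=P+\rO(e^{-\mu x})$ with $\deg P\le n-1$, and this expansion may be differentiated three times. Since $\cD(w-\Psi)<\infty$, the coefficient of $x^{n-1}$ is $a$.

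If $\delta>\bar\delta$, the Fourier coefficients in time satisfy $(\cS-ij\Omega_*)w_j=N_j$. For $|j|\ne1$, Lemma \ref{l:symbol} implies that $|S(\nu)-ij\Omega_*|\ge c(1+|j|+|\nu|^4)$ on a strip $|\real\nu|\le\mu$ independent of $j$. Since $w_j$ is tempered, it follows that $\|e^{\mu x}w_j\|_{H^1}\le C\jb{j}^{-3/4}\|e^{\mu x}N_j\|$. By the Cauchy-Schwarz inequality these modes sum to $\rO(e^{-\mu x})$. The only imaginary root of $S-i\Omega_*$ is the double root $ik_*$. So $w_1=\overline{w_{-1}}=(b_1x+b_0)e^{ik_*x}+\rO(e^{-\mu x})$, again with derivatives, and the bound on $\cD$ forces $b_1=a/2$.

For uniqueness, let $z$ be the weighted difference of two solutions with the same $a$. If $n=2$, then $z$ is bounded and Lemma \ref{l:liouville} gives $z=0$. If $n=3$, then $\alpha=0$ and, as above, $z=b_1x+b_0+\rO(e^{-\mu x})$ with derivatives. Thus $J(+\infty)=-2\delta^2\eta_*b_1^2\le0$, and Lemma \ref{l:flux} gives $z=0$.
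\end{proof}

It remains to describe the wake. For part (i) we project orbits to the $(q,q')$-plane, a device used for conservative fourth order equations by van den Berg \cite{vdB}.

\begin{proof}[Proof of Theorem \ref{t:ex}(i)]
Along stationary solutions of \eqref{e:mov},
\[
H=\tfrac12\delta^2q''^2-\delta^2q'q'''+\tfrac12q'^2+F(q)\quad\text{satisfies}\quad H'=-c_*q'^2 .
\]
So a solution that is bounded on a half-line has $q'\in L^2$ there. It converges to a zero $u_e$ of $f$, and $H\to F(u_e)$. Note that $F(u_e)\ge0$ at all three zeros. Since $q_*$ is not constant, $F(q_*(-\infty))>0$, and so $q_*(-\infty)\in\{u_-,1\}$.

Suppose that $q_*$ has a zero, and let $x_0$ be the largest one. Apply Lemma \ref{l:flux} to compare $q_*$ with $0$ and with its own translates. It shows that $q_*'(x_0)>0$ and that $x\mapsto(q_*,q_*')$ is injective and avoids the origin. Hence the arc $x\ge x_0$ and the segment $\{0\}\times[0,q_*'(x_0)]$ form a Jordan curve in the closed right half-plane. The arc approaches the origin through the fourth quadrant. Points of the open first quadrant near the origin therefore lie inside the curve.

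By \eqref{e:fact}, the equilibrium $0$ is hyperbolic, with the single unstable eigenvalue $\nu_+-\eta_*$. Let $\tilde q$ be a solution in its unstable manifold with $\tilde q,\tilde q'>0$ near $-\infty$. Then $(\tilde q,\tilde q')$ starts inside the curve. By Lemma \ref{l:flux} it meets neither the arc nor the origin. It cannot reach the rest of the segment, because $\tilde q'\le0$ at a first zero of $\tilde q$. So $\tilde q$ is bounded and global. Along $\tilde q$, the function $H$ decreases strictly from $0$ to some $F(u_e)\ge0$, a contradiction.

Thus $q_*>0$ and $q_*(-\infty)=1$. Replacing $f$ by $-f(-\,\cdot)$ gives the claims on $q_{-1}$. Finally, let $q$ be any front from $1$ to $0$ with speed $c_*$. By \eqref{e:fact} and the stable manifold theorem, $q=\rO(e^{-3\eta_*x/4})$. Since $\nu_+\ge4\eta_*$, variation of constants gives \eqref{e:tail} for some $a\in\R$. Hence $q=q_a$, and $q(-\infty)=1$ forces $a>0$.
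\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ex}(ii)]
Write $q=q_*$ and $\dot q=q_t-c_*q_x$, and set
\[
E=\tfrac12\delta^2q_{xx}^2+\tfrac12q_x^2-F(q),\qquad B=\delta^2q_{xx}\dot q_x-\delta^2q_{xxx}\dot q+q_x\dot q .
\]
Then $E_t-c_*E_x=B_x-\dot q^2$ in the sense of distributions. Denoting time averages by a bar, we get $(c_*\bar E+\bar B)'=\overline{\dot q^2}$. The function $c_*\bar E+\bar B$ is bounded and vanishes at $+\infty$. Also $\dot q\not\equiv0$, since otherwise $q$ would be periodic in $x$. By the bounds of Lemma \ref{l:bound}, it follows that $\dot q\to0$ and $B\to0$ uniformly as $x\to-\infty$, and that $\bar E(-\infty)<0$.

The solution $u(t,x)=q(t,x-c_*t)$ of \eqref{e:efk} satisfies $u(t+T_*,x+c_*T_*)=u(t,x)$, and $u_t\to0$ locally uniformly as $t\to\infty$. So a subsequence of $u(t_j+\cdot,\cdot)$ converges, with four $x$-derivatives, to a $c_*T_*$-periodic equilibrium $u_\infty$. Its mean energy density is $\bar E(-\infty)<0$, so $u_\infty\ne0$. If $f$ is odd, uniqueness and \eqref{e:sym} give $-q=q_{-1}=q(\cdot+T_*/2,\cdot)$, which implies the last claim.
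\end{proof}

\section{Spectral stability -- proof of Theorem \ref{t:spec}}\label{s:spec}

\begin{proof}[Proof of Theorem \ref{t:spec}]
Apply Lemma \ref{l:liouville} to $\phi=e^{\eta_*x}v$, with $V=g'(q_*)\ge0$. This covers eigenfunctions of $\mathcal L$, since $H^4(\R)\subset L^\infty(\R)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:kpp}]
From $3\delta^2\eta_*^4=\eta_*^2-1$ we get $c_*=\frac23\eta_*+\frac4{3\eta_*}\ge\frac43\sqrt2$. Taking $\nu=2\sqrt2$ gives $m_*\ge-\frac{64}{12}+8+\frac{16}3=8$, and taking $\nu^2=1/(2\delta^2)$ gives $m_*\ge1/(4\delta^2)$.

In case (a), replace $f$ by the odd extension of $f|_{[0,\infty)}$, which satisfies \eqref{e:F}. Since $q_*>0$, this changes neither the equation for $q_*$ nor $\mathcal A$.

In case (b), first continue $f|_{[0,1]}$ by its tangent line at $1$, and then extend oddly. It suffices to show that the resulting $q_*$ is monotone, since its range then lies in $[0,1]$. Let $\nu_0$ be the maximizer in the definition of $m_*$, so that $S(\nu_0+\eta_*)=1+m_*$. By \eqref{e:fact}, the inverse of $S(\partial_x+\eta_*)$ on bounded functions is convolution with a kernel $G>0$, and $\int Ge^{-\nu_0x}dx=1/(1+m_*)$. We have
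\[
q_*'=G*\big(g'(q_*)q_*'\big),\qquad0\le g'(q_*)<1+m_* .
\]
The equilibrium $1$ is hyperbolic with two unstable eigenvalues. They are real and distinct because $0<-f'(1)<m_*$. So $q_*'$ has a fixed sign near $-\infty$, and either its positive or its negative part vanishes there. Call that part $y\geq 0$. Then $y\le G*(g'(q_*)y)$, and integrating against $e^{-\nu_0x}$ gives $y=0$.
\end{proof}

\section{The adjoint flow}\label{s:adj}

Throughout this section and the next, $Y_1\lesssim Y_2$ means $Y_1\le C\ell^CY_2$, where $\ell\ge1$ is a length specified below. We set $b=1-\theta/2$, so that
\begin{equation}\label{e:exps}
b\ge\tfrac34,\qquad 2b-\tfrac12=\tfrac32-\theta\le b+\theta .
\end{equation}
Let $p(t,x)=t^{-1}\Phi(xt^{-\theta})$, where, with $D$ from \eqref{e:root},
\[
\Phi(y)=\frac{y}{2\sqrt{\pi D}}\,e^{-y^2/(4D)}\quad(n=2),\qquad
\Phi(y)=\frac{y}{(3D)^{1/3}}\operatorname{Ai}\Big(\frac y{(3D)^{1/3}}\Big)\quad(n=3).
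\]
For $x>0$ this is the classical inverse Laplace transform of $e^{-(\lambda/D)^\theta x}$. In particular,
\begin{equation}\label{e:p}
p_t=D(-\partial_x)^np,\qquad\int_0^\infty x^{n-1}p\,dx=(n-1)!\,D,\qquad\|\partial_x^jp(t)\|_{L^2(\R_+)}=C_jt^{-b-j\theta}.
\end{equation}
We have $\Phi(0)=0\ne\Phi'(0)$. Every derivative of $\Phi$ is $\rO(e^{-y})$ as $y\to\infty$ and is polynomially bounded as $y\to-\infty$. We set
\[
\Pi(t,x)=e^{i(\Omega_*t-k_*x)}p(t,x).
\]

We first study $\zeta_t=\cS^*\zeta$ on a half-line. For $\real\lambda>0$, the equation $S(\nu)=\lambda$ has no imaginary root. Letting $\lambda\to+\infty$, we see that exactly two roots $\nu_1,\nu_2$ have positive real part. The solutions of $\cS^*\zeta=\lambda\zeta$ in $L^2(\R_+)$ are therefore $\zeta(0)\tilde K_0+\zeta'(0)\tilde K_1$, where
\[
\tilde K_0=\frac{\nu_2e^{-\nu_1x}-\nu_1e^{-\nu_2x}}{\nu_2-\nu_1},\qquad\tilde K_1=\frac{e^{-\nu_1x}-e^{-\nu_2x}}{\nu_2-\nu_1}.
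\]

\begin{lemma}\label{l:poisson}
The $\tilde K_j$ are the Laplace transforms of real kernels $K_j(t,x)$. There are $c_j\in\C$ such that
\[
\|K_j(t)\|_{L^2(\R_+)}\le Ct^{-7/8}\quad(t\le1),\qquad\|K_j(t)-\real[c_j\Pi(t)]\|_{L^2(\R_+)}\le Ct^{-b-\theta}\quad(t\ge1).
\]
\end{lemma}

\begin{proof}
For small $\eps>0$, let $\Gamma=\{\real\lambda=-\eps\,|\,|\imag\lambda|-\Omega_*|\}$. We claim that $\tilde K_j$ continues analytically, with values in $L^2(\R_+)$, up to $\Gamma\setminus\{\pm i\Omega_*\}$. Note that $\tilde K_j$ is a symmetric entire function of $(\nu_1,\nu_2)$, so collisions of these two roots are harmless.

For large $|\lambda|$ with $|\arg\lambda|\le3\pi/4$, the quantities $\real\nu_1$, $\real\nu_2$, $|\nu_1|$, $|\nu_2|$ and $|\nu_1-\nu_2|$ are all comparable to $|\lambda|^{1/4}$. Hence $\|\tilde K_j\|_{L^2(\R_+)}\le C|\lambda|^{-1/8}$. Near a compact subset of $i\R\setminus\{\pm i\Omega_*\}$, no root is imaginary, by Lemma \ref{l:symbol}.

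For $\lambda$ near $i\Omega_*$, \eqref{e:root} gives $n$ roots near $ik_*$, and the others stay away from $i\R$. When $\lambda-i\Omega_*>0$, exactly one of these $n$ roots has positive real part. It continues as
\[
\nu_1=ik_*+\xi+\rO(\xi^2),\qquad\xi=\big((\lambda-i\Omega_*)/D\big)^\theta .
\]
Since $\real D>0$, we have $\real\xi\ge c|\xi|$ on and to the right of $\Gamma$ if $\eps$ is small. The root $\nu_2$ is simple, hence analytic, at $i\Omega_*$, and it has positive real part there. The point $-i\Omega_*$ is handled by conjugation. This proves the claim, and it shows that near $i\Omega_*$
\[
\tilde K_j=\tilde c_je^{-ik_*x-\xi x}+r_j(x)+\rO(|\xi|^{1/2})\quad\text{in }L^2(\R_+),
\]
where $\tilde c_j\in\C$ and $r_j\in L^2(\R_+)$ do not depend on $\lambda$.

Set $K_j(t)=\frac1{2\pi i}\int_\Gamma e^{\lambda t}\tilde K_j\,d\lambda$. The singularity $|\xi|^{-1/2}$ is integrable, and $K_j$ has Laplace transform $\tilde K_j$ by Cauchy's formula. The estimate for large $\lambda$ gives the bound for $t\le1$. For $t\ge1$, the part of $\Gamma$ away from $\pm i\Omega_*$ and the term $r_j$ contribute $\rO(e^{-ct})$. The first term gives $\tilde c_j\Pi(t)+\rO(e^{-ct})$, and the remainder gives $\rO(t^{-1-\theta/2})=\rO(t^{-b-\theta})$. If $\Omega_*\ne0$, the point $-i\Omega_*$ contributes the complex conjugate.
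\end{proof}

\begin{prop}\label{p:adj}
Let $V(t,x)\ge0$ be bounded, with $V\ge1$ for $x\le-\ell$ and $V=0$ for $x>\ell$. Let $\zeta_t=\cS^*\zeta-V\zeta$, where $\zeta(0)$ is real, supported in $[-\ell,\ell]$, and $\|\zeta(0)\|\le1$. For every $T\ge4$ there are $\tau\in[T/2,T]$ and $m\in\C$ such that
\[
|m|\lesssim1,\qquad\big\|\zeta(\tau)-\mathbf 1_{x>0}\real[m\Pi(\tau)]\big\|\lesssim T^{\theta-3/2}.
\]
The constants do not depend on $V$.
\end{prop}

\begin{proof}
Let $h(t)^2=\cD(\zeta)+\int V\zeta^2$. By \eqref{e:energy}, $\|\zeta\|$ is nonincreasing and $\|h\|_{L^2(t,\infty)}\le\|\zeta(t)\|$. By \eqref{e:poinc},
\begin{equation}\label{e:trace}
\|\zeta(t)\|_{L^2(-\infty,\ell)}+|\zeta(t,\ell)|+|\zeta_x(t,\ell)|\lesssim h(t).
\end{equation}
On $x>\ell$ both $V$ and $\zeta(0)$ vanish, so the Laplace transform gives
\begin{equation}\label{e:rep}
\zeta(t,\ell+x)=\sum_{j=0,1}\int_0^tK_j(t-s,x)\,\partial_x^j\zeta(s,\ell)\,ds,\qquad x>0 .
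\end{equation}
Thus $\|\zeta(t)\|\lesssim h(t)+\int_0^tK(t-s)h(s)\,ds$, where $K=\sum_j\|K_j\|_{L^2(\R_+)}$. For $t\ge1$, Lemma \ref{l:poisson} gives $K(t)\le Ct^{-b}$ and $\int_0^tK\le Ct^{1-b}$.

Suppose that $\|\zeta(t)\|\lesssim\jb{t}^{-\beta}$ for some $\beta\ge0$ with $\beta\ne\frac12$. The Cauchy-Schwarz inequality on dyadic intervals gives $\int_0^Th\lesssim1+T^{1/2-\beta}$. Now take the $L^2$ norm over $t\in[T/2,T]$, split the convolution at $s=T/4$, and apply Young's inequality to the part $s>T/4$. We obtain
\[
T^{1/2}\|\zeta(T)\|\lesssim T^{-\beta}+T^{1/2-b}\big(1+T^{1/2-\beta}\big)+T^{1-b-\beta}.
\]
So $\beta$ improves to $\min\{b,\beta+b-\frac12\}$. Using this with $\beta=0,\frac15,\frac25,\frac35$ in turn, we reach $\beta=b$. Consequently
\[
\|h\|_{L^2(T/4,\infty)}\lesssim T^{-b},\qquad\int_0^\infty h\,ds\lesssim1,\qquad\int_0^Tsh\,ds\lesssim T^{3/2-b}.
\]

By the same use of Young's inequality, the part of $\zeta$ in $x<\ell$ and the part $s>T/4$ of \eqref{e:rep} have root mean square norm $\lesssim T^{1/2-2b}$ over $t\in[T/2,T]$. Choose $\tau$ at which both obey this bound. For $s<T/4$, Lemma \ref{l:poisson} and \eqref{e:p} give
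\[
\big\|K_j(\tau-s)-\real[c_je^{-i\Omega_*s}\Pi(\tau)]\big\|_{L^2(\R_+)}\le C\big(T^{-b-\theta}+sT^{-b-1}\big).
\]
Finally, $\mathbf 1_{x>0}\,p(\tau)$ lies in $H^1(\R)$, so translating it by $\ell$ changes it by $\rO(\ell T^{-b-\theta})$ in $L^2$. By \eqref{e:exps}, the claim follows with $m=e^{ik_*\ell}\sum_jc_j\int_0^{T/4}e^{-i\Omega_*s}\partial_x^j\zeta(s,\ell)\,ds$.
\end{proof}

We now return to \eqref{e:lin}. We call a real solution on $t\ge0$ \emph{admissible} if
\begin{equation}\label{e:adm}
0\le V\le C_0\min\{1,e^{-\eta_*x/2}\},\qquad|z|\le M\min\{e^{\eta_*x},\jb{x}^2\}
\end{equation}
for some $C_0$ and some $M\ge3$. From now on
\[
\ell=\log^2(t+M),\qquad L=2\ell t^\theta,\qquad I(t)=\|z(t)\|_{L^2(-\ell,\ell)} .
\]
Constants may depend on $C_0$, but not on $M$. Since $e^{-c\ell}$ decays faster than every power of $t+M$, \eqref{e:adm} gives, for each fixed $j$,
\begin{equation}\label{e:source}
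\int\jb{x}^j|Vz(t)|\,dx\lesssim I(t)+\jb{t}^{-2}.
\end{equation}

\begin{corollary}\label{c:dual}
If $z$ is admissible and $t\ge8$, there is $s\in[t/2,3t/4]$ such that
\[
I(t)\lesssim\Big|\int_0^\infty z(s)\Pi(t-s)\,dx\Big|+t^{\theta-3/2}\|z(s)\|_{L^2(-\infty,L)}+t^{-2}.
\]
\end{corollary}

\begin{proof}
Fix $t$, and assume $I(t)>0$. Let $\tilde V=V\mathbf 1_{x\le\ell}+\mathbf 1_{x\le-\ell}$, where $V=0$ for negative times. By \eqref{e:adm}, $\|(\tilde V-V)z\|\le CMe^{-c\ell}$ at all times. Let $\zeta$ solve the adjoint equation with potential $\tilde V(t-\cdot,\cdot)$ and $\zeta(0)=\mathbf 1_{[-\ell,\ell]}z(t)/I(t)$. Apply Proposition \ref{p:adj} with $T=t/2$, and set $s=t-\tau$. Duality gives
\[
I(t)=\int z(s)\zeta(\tau)\,dx+\rO(t^{-2}).
\]
By \eqref{e:weighted} with $\mu=\eta_*t^{-\theta}$, we have $\|e^{\mu(x-\ell)}\zeta(\tau)\|\le C$. Hence the region $x>L$ contributes $\rO(t^{-2})$ to the last integral. By the decay of $\Phi$, the same is true of $\int z(s)\Pi(\tau)\,dx$. On $x<L$ we use Proposition \ref{p:adj} and the Cauchy-Schwarz inequality.
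\end{proof}

\section{Front selection -- proof of Theorem \ref{t:sel}}\label{s:sel}

We first evaluate the main term in Corollary \ref{c:dual}. Taylor expansion of $\Phi$ gives, for $t\ge1$ and $0\le\vartheta\le1$,
\begin{equation}\label{e:taylor}
|p(t,x)-\Phi'(0)t^{-1-\theta}x|\le Ct^{-1-\theta-\vartheta\theta}|x|^{1+\vartheta}\jb{\min\{x,0\}}^C .
\end{equation}

\begin{lemma}\label{l:pair}
Let $z$ be admissible with $z(0)\in L^2$, and set $\bar z(t)=t^{-1}\int_0^t\|z(s)\|\,ds$. For $t\ge8$ and $s\in[t/2,3t/4]$,
\[
\int_0^\infty z(s)\Pi(t-s)\,dx=\int z(0)\Pi(t)\,dx-\int_0^s\!\!\int Vz(s')\,\Pi(t-s')\,dx\,ds'+\mathcal E,
\]
where $|\mathcal E|\lesssim t^{\theta-3/2}\bar z(t)+t^{-2}$.
\end{lemma}

\begin{proof}
Differentiate $\int_\R z(s')\Pi(t-s')\,dx$ in $s'$. By \eqref{e:root} and \eqref{e:p}, $|\cS^*\Pi-\Pi_t|\le C\sum_{n<j\le4}|\partial_x^jp|$. At times in $[t/4,t]$, this residual is $\rO(t^{-1-b-\theta})$ in $L^2(\R_+)$, and it is $\rO(t^{-2-\theta}\jb{x}^C)$ for $x<0$. The omitted integral of $z(s)\Pi(t-s)$ over $x<0$ is controlled by $|\Pi|\le Ct^{-1-\theta}\jb{x}^C$. For both terms, the region $x<-\ell$ contributes $\rO(t^{-2})$ by \eqref{e:adm}. Since $\|z\|$ is nonincreasing, $\|z(s)\|\le2\bar z(t)$. The bound now follows from \eqref{e:exps}.
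\end{proof}

Let $d=1/(4n-4)$, that is, $d=\frac14$ if $n=2$ and $d=\frac18$ if $n=3$.

\begin{prop}\label{p:decay}
Let $z$ be admissible, with $\|z(0)\|+\|\jb{x}z(0)\|_{L^1}\le1$, and set $N=Vz$. Then $I(t)\lesssim\jb{t}^{-1-\theta}$ and $\|z(t)\|\lesssim\jb{t}^{-3d}$. Moreover,
\begin{equation}\label{e:mass}
\hat z(0,k_*)=\int_0^\infty e^{-i\Omega_*s}\hat N(s,k_*)\,ds .
\end{equation}
\end{prop}

\begin{proof}
Combining Corollary \ref{c:dual}, Lemma \ref{l:pair}, \eqref{e:source}, and \eqref{e:taylor} with $\vartheta=0$, we get
\begin{equation}\label{e:boot}
I(t)\lesssim t^{-1-\theta}\Big(1+\int_0^tI\Big)+t^{\theta-3/2}\,\bar z(t),\qquad t\ge8 .
\end{equation}
Since $I\le1$, $\bar z\le1$ and $\theta-\frac32\le-1$, applying \eqref{e:boot} $n$ times gives $I\lesssim\jb{t}^{-1}$. We claim that, for $1\le\beta\le1+\theta$,
\begin{equation}\label{e:claim}
I(t)\lesssim\jb{t}^{-\beta}\quad\Longrightarrow\quad\|z(t)\|\lesssim\jb{t}^{-d(1+2n(\beta-1))},
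\end{equation}
and that \eqref{e:mass} holds if $\beta>1$. Grant this for the moment. Then \eqref{e:claim} with $\beta=1$ and \eqref{e:boot} allow $\beta=\frac54$. A second round allows $\beta=1+\theta$, and \eqref{e:claim} then gives $\|z\|\lesssim\jb{t}^{-3d}$.

We prove \eqref{e:mass} by a Laplace transform identity like the one in \cite{BBD}. For small $\nu>0$, the number $\lambda=S(ik_*+\nu)$ has positive real part. The function $y(t)=\int e^{-(ik_*+\nu)x}z\,dx$ is bounded, and $y'=\lambda y-\int e^{-(ik_*+\nu)x}N\,dx$. Hence
\[
y(0)=\int_0^\infty e^{-\lambda s}\int e^{-(ik_*+\nu)x}N\,dx\,ds .
\]
By H\"older's inequality and \eqref{e:adm}, the inner integral is at most $(CM)^{2\nu/\eta_*}\|N(s)\|_{L^1}^{1-2\nu/\eta_*}$ in modulus. If $\beta>1$, dominated convergence as $\nu\to0$ gives \eqref{e:mass}.

To prove \eqref{e:claim} it suffices to consider $k\ge0$, because $z$ is real. Write $\xi=k-k_*$ and $\Lambda=S(ik)-i\Omega_*$. Lemma \ref{l:symbol} gives $\real\Lambda\le-c|\xi|^{2n-2}$, so that $\||\xi|^je^{t\Lambda}\|_{L^2(k>0)}\le Ct^{-d(1+2j)}$ for $j\ge0$. Duhamel's formula reads
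\[
e^{-i\Omega_*t}\hat z(t,k)=e^{t\Lambda}\hat z(0,k)-\int_0^te^{(t-s)\Lambda}e^{-i\Omega_*s}\hat N(s,k)\,ds .
\]
With \eqref{e:source}, this proves \eqref{e:claim} for $\beta=1$. For $\beta>1$, subtract $e^{t\Lambda}$ times the difference of the two sides of \eqref{e:mass}. The terms with $s>t/2$ have norm $\lesssim t^{-d+1-\beta}$, which suffices because $2dn\le1$. The remaining terms are pointwise
\[
\lesssim|e^{t\Lambda/2}|\Big(\min\{1,|\xi|\}+\int_0^{t/2}\min\{1,s|\Lambda|\}\jb{s}^{-\beta}ds\Big)\le C|e^{t\Lambda/2}|\,|\xi|^{n(\beta-1)} .
\]
Here we used $n(\beta-1)\le1$, and $|\Lambda|\le C|\xi|^n$ for $|\xi|\le1$. This proves \eqref{e:claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sel}]
Let $u$ now denote the solution of \eqref{e:mov} with data $u_0\in X$. Set $w=e^{\eta_*x}u$ and $N=e^{\eta_*x}g(u)$.

\medskip\noindent\emph{Step 1: the amplitude.} By Lemma \ref{l:bound}, $u$ is bounded. So $w$ solves \eqref{e:lin} with a bounded $V\geq 0$, and $\|w\|$ is nonincreasing. Duhamel's formula gives $\|w(t)\|_{L^\infty}\le C\|w(0)\|_{L^\infty}$ for $t\le1$, and $\|w(t)\|_{L^\infty}\le C\|w(t-1)\|$ for $t\ge1$. Hence $|u|\le C\min\{1,e^{-\eta_*x}\}$. By \eqref{e:V}, $w$ is admissible, with constants depending only on $\|u_0\|_{L^\infty}$ and $\|w(0)\|_{L^2\cap L^\infty}$.

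Since $r>2$, Proposition \ref{p:decay} applies to a multiple of $w$. Uniformly on bounded subsets of $X$, we get
\begin{equation}\label{e:wdecay}
\|w(t)\|\lesssim\jb{t}^{-3d},\qquad\int\jb{x}^j|N(t)|\,dx\lesssim\jb{t}^{-1-\theta}.
\end{equation}
Let $\iota=1$ if $\delta\le\bar\delta$ and $\iota=\frac12$ otherwise, and define
\[
\cM(u_0)=\int xe^{-ik_*x}w(0)\,dx-\int_0^\infty\!\!\int xe^{-i(k_*x+\Omega_*s)}N\,dx\,ds,\qquad A(u_0)=\frac{\Phi'(0)}{\iota\,(n-1)!\,D}\,\cM(u_0).
\]
For $\delta\le\bar\delta$, $\cM$ is real and the prefactor is positive. By \eqref{e:energy}, $w(t)\in L^2$ depends continuously on $u_0$. Also $|N|\le Ce^{-\eta_*|x|}$. So $A$ is continuous, by \eqref{e:wdecay} and dominated convergence.

\medskip\noindent\emph{Step 2: convergence.} Fix $0<\vartheta<\min\{1,r-2\}$ and let $\kappa_0=\min\{\vartheta\theta,\frac15\}$. For both values of $n$,
\begin{equation}\label{e:gain}
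\tfrac32-\theta+3d\ge1+\theta+\kappa_0 .
\end{equation}
Fix a large $t$, let $a=a(t)$, and set $Q=e^{\eta_*x}q_a$. We keep $a$ frozen, so that $q_a$ is an exact solution. Let $s\in[t/2,3t/4]$.

We apply Lemma \ref{l:pair} to $w$ and insert \eqref{e:taylor}. We then replace $(t-s')^{-1-\theta}$ by $t^{-1-\theta}$ and extend the time integral to infinity. By \eqref{e:wdecay}, each of these two changes costs $\lesssim t^{-1-2\theta}$. Together with \eqref{e:gain}, this yields
\begin{equation}\label{e:wpair}
\Big|\int_0^\infty w(s)\Pi(t-s)\,dx-\Phi'(0)\cM(u_0)\,e^{i\Omega_*t}t^{-1-\theta}\Big|\lesssim t^{-1-\theta-\kappa_0}.
\end{equation}

If $a\ne0$, then by \eqref{e:sym} $q_a$ is a translate of $q_{\pm1}$, with spatial shift $\eta_*^{-1}\log|a|=\rO(\log t)$. So \eqref{e:tail} gives $|Q|\le C\min\{e^{\eta_*x},\jb{x}^2\}$ with $C$ independent of $t$, and
\[
\|Q(s)\|_{L^2(-\infty,L)}\lesssim|a|L^{n-1/2}\lesssim t^{-3\theta/2}\le t^{-3d},
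\]
as well as
\[
\big|Q(s,x)-\real[ax^{n-1}e^{i(k_*x+\Omega_*s)}]\big|\lesssim|a|\jb{x}^{n-2},\qquad x\ge0 .
\]
All of this is trivial if $a=0$. We have $\int_0^\infty\jb{x}^{n-2}|p(t-s)|\,dx\le Ct^{-\theta}$. If $k_*>0$, an integration by parts gives $\int_0^\infty xe^{-2ik_*x}p(t-s)\,dx=\rO(t^{-\theta})$. Hence, by \eqref{e:p},
\begin{equation}\label{e:Qpair}
\Big|\int_0^\infty Q(s)\Pi(t-s)\,dx-\iota\,(n-1)!\,D\,a\,e^{i\Omega_*t}\Big|\lesssim t^{-1-2\theta}.
\end{equation}

By the choice of $a$, the main terms in \eqref{e:wpair} and \eqref{e:Qpair} agree. The difference $z=w-Q$ is admissible, with constants independent of $t$. Corollary \ref{c:dual} and \eqref{e:gain} therefore give
\[
\|w(t)-Q(t)\|_{L^2(-\ell,\ell)}\lesssim t^{-1-\theta-\kappa_0}.
\]
For $x\ge\ell$ we have $|u|+|q_a|\le C\jb{x}^2e^{-\eta_*x}$. So on the half-line $\eta_*x\ge-(1+\theta+\kappa_0/2)\log t$, the $L^2$ norm of $u(t)-q_a(t)$ is $\lesssim t^{-\kappa_0/2}$. This function is uniformly Lipschitz in $x$, so its supremum there is $\lesssim t^{-\kappa_0/3}$. This proves \eqref{e:sel} with $\kappa=\kappa_0/4$.

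\medskip\noindent\emph{Step 3: the set $\mathcal U$.} It is open because $A$ is continuous. Let $\phi$ be real, bounded and compactly supported, with $\hat\phi(k_*)\ne0$. For large $R$ and $R^{-r-1}\le\eps\le1$, set
\[
\tilde u_0=u_0+\eps e^{-\eta_*x}\phi(x-R),
\]
and let $\tilde w$ be the corresponding weighted solution. By Step 1, $\tilde w-w$ is admissible with constants independent of $R$ and $\eps$. Hence $z=(\tilde w-w)/(C_1\eps R)$ satisfies the hypotheses of Proposition \ref{p:decay}, with a fixed $C_1$ and with $M=R^{r+1}$. Therefore
\[
\int_R^\infty\!\!\int|xVz|\,dx\,dt\le CR^{-\theta}(\log R)^C .
\]
For $t\le R$, \eqref{e:weighted} with $\mu=R^{-1/2}$ gives $\|e^{-\mu x}z(t)\|\le Ce^{-\sqrt R}$, and so $\int|xVz|\,dx\le CR^{3/4}e^{-\sqrt R}$. The nonlinear terms of the two solutions differ by $V(\tilde w-w)$. We conclude that
\begin{equation}\label{e:pert}
\cM(\tilde u_0)-\cM(u_0)=\eps R\big(e^{-ik_*R}\hat\phi(k_*)+\mathrm o(1)\big),\qquad R\to\infty .
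\end{equation}
If $A(u_0)=0$, take $\eps=R^{-r-1}$. Then $\|\tilde u_0-u_0\|_X\le C/R$, and $\tilde u_0\in\mathcal U$ for large $R$. So $\mathcal U$ is dense.

For the last claim, take $u_0=0$, $\eps=1$ and $\phi=e^{\eta_*x}v$. Then $\tilde u_0$ is the translate by $R$ of $e^{-\eta_*R}v$. By \eqref{e:mass}, translating the data by $R$ multiplies $\cM$ by $e^{(\eta_*-ik_*)R}$. So \eqref{e:pert} gives $\cM(e^{-\eta_*R}v)=Re^{-\eta_*R}(\hat\phi(k_*)+\mathrm o(1))$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sh}]
With the stated constants, the weighted equation is \eqref{e:lin} with $g(u)=u^3$, and $S$ is given by \eqref{e:S} with $\delta=1$, $\alpha=0$ and $k_*>0$. In the time-periodic case the equation entered in only two other places. In Lemma \ref{l:bound}, inequality \eqref{e:ul} holds for the full linear part, with a fixed constant $C_1$ in place of $C\mu$. We take $Y=\int\varrho\,(u^2+u_x^2/(4C_1))$ and absorb $C_1u^2$ using $-u^4$. In the proof of Theorem \ref{t:ex}(ii), we take $f(u)=(\gamma-1)u-u^3$, and we multiply the terms $\frac12q_x^2$ in $E$ and $q_x\dot q$ in $B$ by $-2$. Everything else is unchanged.
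\end{proof}

\end{document}
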